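\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Extremal process under selection]{Extremal process and cut-off profile for Brunet-Derrida particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Brownian particles that branch and are selected according to their ranks. The class contains the $N$-BBM and the pairwise system of Groisman, Jonckheere and Mart\'inez. We prove that in equilibrium the rightmost particle is at distance $(\log N)/\sqrt2+O(1)$ from the median, with Gumbel fluctuations. The leading particles converge to the extremal process of branching Brownian motion, with the derivative martingale replaced by an explicit constant. Behind them, the empirical distribution follows the Brunet-Derrida cut-off profile wherever that profile predicts many particles. These statements hold from arbitrary initial conditions at all times much larger than $(\log N)^2$, and this time scale is sharp.
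\end{abstract}

\maketitle

\section{Introduction}

The F-KPP equation
\begin{equation}\label{KPP}
\partial_t u=\tfrac12\partial_x^2u+u-u^2,\qquad x\in\R,\ t>0,
\end{equation}
is tied to particle systems in two ways. On the one hand, it governs the extremes of branching Brownian motion (BBM), which are well understood. Bramson \cite{Br} located the rightmost particle, and Lalley and Sellke \cite{LS} showed that its limit law is a randomly shifted Gumbel law. The point process of the leading particles, studied by Brunet and Derrida \cite{BD11}, was identified in \cite{ABBS,ABK}. On the other hand, \eqref{KPP} and its relatives are hydrodynamic limits of populations kept at size $N$ by selection. Examples are the $N$-BBM \cite{M,DFPS}, in which the leftmost particle is removed at each birth, and the system of Groisman, Jonckheere and Mart\'inez \cite{GJM}, in which particles meet in pairs and the left one joins the right one. This article is about the extremes of these finite populations.

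The leading particles are the basis of the physical theory of such systems. Brunet and Derrida \cite{BD97} proposed that a front made of $N$ particles ends at distance
\[
L=\frac{\log N}{\sqrt2}
\]
from its bulk, and that its density in between is proportional to $e^{-\sqrt2x}\sin(\pi x/L)$. They deduced that its speed is $\sqrt2-\pi^2/(\sqrt2\log^2N)$ to first order. The finer theory of Brunet, Derrida, Mueller and Munier \cite{BDMM} starts from the hypothesis that the width of the front is typically $L+O(1)$, with exponentially unlikely excursions beyond. See \cite[Section 1.3]{M} for an account.

Several consequences of this picture have been proved. B\'erard and Gou\'er\'e \cite{BG} obtained the correction to the speed for branching random walks with selection, and Mueller, Mytnik and Quastel \cite{MMQ} did so for the noisy F-KPP equation. Convergence of the speeds to $\sqrt2$ is shown in \cite{GJM} for the pairwise system and in \cite{GSL} for rank-dependent systems. Mercer \cite{Me} found the correction for a related family. Maillard \cite{M} determined the fluctuations of the quantiles of the $N$-BBM on the time scale $\log^3N$, for particles initially sampled from a sine profile. Berestycki and Tough \cite{BT} proved that the bulk of the stationary $N$-BBM converges to the minimal traveling wave. These results do not locate the leading particles. Bounds of order $\log N$ on the width of the cloud are available \cite{BG,BZ}, but we know of no proof that the width is tight after centering.

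Here we prove that the distance from the median to the rightmost particle, minus $L$, converges to a Gumbel law, and we identify the limit of the whole point process at the tip. We also prove the sine profile, from the bulk up to any diverging distance from the tip. The results (i) hold for a general class of rank-dependent systems, including the two above, (ii) depend on the selection rule only through the minimal traveling wave, and (iii) require nothing of the initial condition, so that they apply in equilibrium.

As in \cite{BBS,M}, we approximate the front by a linear evolution between two absorbing barriers. We need the position of the barriers only up to a power of $\log L$. A pigeonhole argument shows that any initial condition quickly reaches a state in which this uncertainty is irrelevant. The weighted profile then follows the heat equation on an interval of length about $L$. Its slope at the left end fixes the position of the bulk, by a matching argument in the spirit of \cite{NRR}. Its slope at the right end fixes the intensity of leading particles. The two slopes of a sine arch are equal, and this determines the width of the front to order one.

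Section \ref{sec:mod} contains the model and the statements. The linear approximation is proved in Section \ref{sec:lin}. Sections \ref{sec:bulk} and \ref{sec:tip} treat the two ends of the front, and Section \ref{sec:proofs} concludes.

\section{Model and main results}\label{sec:mod}

There are $N$ particles, moving as independent standard Brownian motions. We rank them from the right, $\xi[1]\ge\dots\ge\xi[N]$, with ties broken by label. For $i\ne j$, at rate $q_N(i,j)\ge0$ the particle of rank $i$ branches and the particle of rank $j$ is removed. If $\theta_{ij}$ moves the particle of rank $j$ to $\xi[i]$, the generator of $(\xi_t)_{t\ge0}$ is
\[
\mathcal LF(\xi)=\frac12\sum_{i=1}^N\partial^2_{x_i}F(\xi)+\sum_{i\ne j}q_N(i,j)\big(F(\theta_{ij}\xi)-F(\xi)\big).
\]
The birth and death rates of rank $i$ are $b_i=\sum_jq_N(i,j)$ and $d_i=\sum_jq_N(j,i)$. When a fraction $u$ of the particles is above some level, branching and selection change this fraction at mean rate $f_N(u)$, where
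\[
f_N(n/N)=\frac1N\sum_{i\le n}(b_i-d_i),\qquad 0\le n\le N .
\]
We assume throughout that, for some $C,\gamma>0$:
\begin{enumerate}[(H1)]
\item $b_i\le1$ for all $i$;
\item $f_N(u)\ge\max\{0,u-Cu^2\}$;
\item $|f_N(n/N)-f(n/N)|\le CN^{-\gamma}$ for $n<N$, where $f$ is continuous on $[0,1)$ and positive on $(0,1)$.
\end{enumerate}
We set $f(1)=0=f_N(1)$, so $f$ may jump at $1$.

The system of \cite{GJM} has $q_N(i,j)=\one_{i<j}/(N-1)$ and $f(u)=u(1-u)$. The $N$-BBM has $q_N(i,j)=\one_{j=N}$ and $f(u)=u\one_{u<1}$. The hypotheses also cover the conservative $(b,D)$-BBM of \cite{GSL} when $b\le b(1)=1$ and $b,D$ are positive and Lipschitz on $(0,1]$.

\medskip
\noindent{\bf Notation.} We write $\lambda=\sqrt2$, so that $N=e^{\lambda L}$. The median is $m^N_t=\xi_t[\lceil N/2\rceil]$, and $\bar F_N(x,t)$ is the fraction of particles in $(x,\infty)$ at time $t$. Brackets $\langle\cdot,\cdot\rangle$ denote integration, and point measures carry the vague topology. An event holds \emph{w.h.p.} if its probability tends to one as $N\to\infty$. The positive constants $c,C$ may change from line to line and never depend on $N$.

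\medskip
The minimal traveling wave is the nonincreasing $C^1$ solution of
\begin{equation}\label{wave}
\tfrac12w''+\lambda w'+f(w)=0\ \text{ a.e.},\qquad w(-\infty)=1,\quad w(0)=\tfrac12,\quad w(+\infty)=0 .
\end{equation}
It is strictly decreasing where $w<1$, and
\begin{equation}\label{tail}
|w'|\le\lambda w,\qquad w(x)\sim c_w\,xe^{-\lambda x}\quad(x\to\infty),\qquad 0<c_w<\infty .
\end{equation}
The classical construction works in this generality. Solve $p'=2\lambda-2f/p$ backwards from $p(1)=\varepsilon$ and let $\varepsilon\downarrow0$. Since $0<f(u)\le u$, the limit satisfies $0<p(u)\le\lambda u$ on $(0,1)$. Then solve $w'=-p(w)$, extending $w$ by $1$ if it reaches that value. The function $W=e^{\lambda x}w$ vanishes at $-\infty$ and satisfies $0\le W''\le CwW$. It therefore grows subexponentially, $W''$ is integrable, and $c_w=W'(\infty)$ is positive and finite.

\subsection{The leading particles}
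We recall the facts about BBM that we use. Let $X_v(r)$ be the positions at time $r$ of a binary BBM with rate one, started from the origin. For $\varphi:\R\to[0,\infty]$ put
\begin{equation}\label{uphi}
u_\varphi(r,x)=1-E\exp\Big(-\sum_v\varphi\big(X_v(r)-\lambda r-x\big)\Big).
\end{equation}
Say that $\varphi$ is of \emph{type A} if it is finite, continuous and compactly supported, or if $\varphi=\infty\cdot\one_{(a,\infty)}$. By \cite{Br} and \cite[Sections 3 and 4]{ABK}, the limit
\begin{equation}\label{Cphi}
C(\varphi)=\lim_{r\to\infty}\sqrt{\frac2\pi}\int_0^\infty xe^{\lambda x}u_\varphi(r,x)\,dx
\end{equation}
exists for such $\varphi$, and
\begin{equation}\label{Lap}
E\,e^{-\langle\varphi,\cE(\kappa)\rangle}=e^{-\kappa C(\varphi)},\qquad\kappa>0 .
\end{equation}
Here $\cE(\kappa)$ is obtained from a Poisson process with intensity $\kappa c_\star\lambda e^{-\lambda x}dx$ by attaching to each atom an independent copy of the cluster process of BBM, whose rightmost point is at $0$. The number $c_\star>0$ is the constant in the Lalley-Sellke formula. BBM centered at $\lambda r-\frac{3}{2\lambda}\log r$ converges to $\cE(Z_\infty)$, where $Z_\infty$ is the random limit of the derivative martingale \cite{ABBS,ABK}.

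Under selection the limit has the same form, with a deterministic parameter. Let
\[
\cE^N_t=\sum_{i=1}^N\delta_{\xi_t[i]-m^N_t-L}.
\]

\begin{theorem}\label{thm:tip}
Let $t_N/\log^2N\to\infty$. For arbitrary initial conditions, $\cE^N_{t_N}$ converges in law to $\cE(\sqrt\pi\,c_w)$, and for every $x\in\R$
\[
\lim_{N\to\infty}P\Big(\xi_{t_N}[1]-m^N_{t_N}\le\frac{\log N}{\sqrt2}+x\Big)=\exp\big(-\sqrt\pi\,c_wc_\star\,e^{-\sqrt2x}\big).
\]
In particular, both limits hold under any stationary law of the system seen from its leftmost particle.
\end{theorem}

\begin{corollary}\label{cor:diam}
For the stationary $N$-BBM,
\[
\lim_{N\to\infty}P\Big(\xi[1]-\xi[N]\le\frac{\log N}{\sqrt2}+x\Big)=\exp\big(-\sqrt{2\pi}\,c_\star\,e^{-\sqrt2x}\big).
\]
\end{corollary}

\begin{corollary}\label{cor:dyn}
In the setting of Theorem \ref{thm:tip}, the finite-dimensional distributions of $(\cE^N_{t_N+r})_{r\ge0}$ converge to those of a BBM with drift $-\sqrt2$ started from $\cE(\sqrt\pi\,c_w)$.
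\end{corollary}

\noindent{\bf Remark.} The centering has no $\log\log N$ term. By contrast, the maximum of $N$ independent samples from the wave is near $(\log N+\log\log N)/\sqrt2$, and the barrier in \cite{BBS,M} is at $(\log N+3\log\log N)/\sqrt2$. The limit in Corollary \ref{cor:dyn} is one of the fixed points of BBM classified by Chen, Garban and Shekhar \cite{CGS1}.

\subsection{The cut-off profile}
Define $w_N=w$ on $(-\infty,0]$ and
\[
w_N(x)=w(x)\,\frac{\sin(\pi x/L)}{\pi x/L},\qquad 0<x<L .
\]

\begin{theorem}\label{thm:profile}
Let $t_N/\log^2N\to\infty$ and $L-x_N\to\infty$. For arbitrary initial conditions,
\[
\frac{\bar F_N(m^N_{t_N}+x_N,t_N)}{w_N(x_N)}\longrightarrow1\qquad\text{in probability.}
\]
In particular $\|\bar F_N(m^N_{t_N}+\cdot\,,t_N)-w\|_\infty\to0$ in probability.
\end{theorem}

The condition on $x_N$ says exactly that $Nw_N(x_N)\to\infty$. By Theorem \ref{thm:tip} it cannot be removed.

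\subsection{Relaxation}
The condition on $t_N$ cannot be weakened either. Let
\[
\Theta_+(\tau)=\sum_{n\ge1}n^2e^{-\pi^2n^2\tau},\qquad
\Theta_-(\tau)=\sum_{n\ge1}(-1)^{n+1}n^2e^{-\pi^2n^2\tau}.
\]

\begin{theorem}\label{thm:relax}
Let $t=\tau\log^2N$ and $t'=\tau'\log^2N$ with $\tau,\tau'>0$ fixed. If all particles start at the origin, then
\[
\cE^N_t\to\cE\Big(\sqrt\pi\,c_w\frac{\Theta_-(\tau)}{\Theta_+(\tau)}\Big),\qquad
m^N_{t'}-m^N_t-\sqrt2\,(t'-t)\to\frac1{\sqrt2}\log\frac{\Theta_+(\tau')}{\Theta_+(\tau)}
\]
in law. If instead $\xi_0[1]-\xi_0[2]\ge2\log N$, the same holds with $\Theta_+$ and $\Theta_-$ exchanged.
\end{theorem}

\noindent{\bf Remark.} We have $\Theta_+(\tau)\sim c\tau^{-3/2}$ as $\tau\to0$ and $\Theta_+(\tau)\sim e^{-\pi^2\tau}$ as $\tau\to\infty$. The second limit thus interpolates between Bramson's logarithmic delay and the Brunet-Derrida correction to the speed.

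\section{Linear evolution of the front}\label{sec:lin}

From now on we use the moving frame $y_i(t)=\xi_t[i]-\lambda t$. Put
\[
U_t(x)=\bar F_N(x+\lambda t,t),\qquad g_t(x)=e^{\lambda x}U_t(x),\qquad
Y_t=\frac1N\sum_ie^{\lambda y_i(t)}=\lambda\int g_t\,dx .
\]
Note that $g_t\le Y_t$. Let $T=\inf\{t:Y_t>L^2\}$. Before time $T$ there is no particle above $L+2\log L$. We use three auxiliary scales,
\[
\ell_0=(\log L)^2,\qquad \ell=\lceil(\log L)^5\rceil,\qquad s=L^2/\ell^2 .
\]
Thus $\ell$ is smaller than any positive power of $L$, and $e^{\ell_0}$ is larger than any power of $L$. All inequalities are for large $N$. Initial configurations are deterministic unless stated otherwise.

Write $k_N(u)=u-f_N(u)$ and $k(u)=u-f(u)$. Then $Nk_N(n/N)=\sum_{i\le n}(1-b_i+d_i)$. By (H1)-(H3), both $k_N$ and $k$ are \emph{nondecreasing}, and
\begin{equation}\label{k}
0\le k_N(u),\,k(u)\le\min\{u,Cu^2\},\qquad |k_N(u)-k(u)|\le CN^{-\gamma/2}u .
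\end{equation}

\subsection{Embedding in a BBM}
As in \cite{GJM}, we realize the system inside a BBM. Call its particles blue. When a blue particle is removed, leave a red particle in its place. In addition, let the blue particle of rank $i$ give birth to a red one at rate $1-b_i$. Red particles generate independent BBMs. Every particle now branches at rate one and none dies, so blue and red together form a BBM.

In the moving frame, the many-to-one formula for a BBM started at $y$ reads
\begin{equation}\label{mto}
E\sum_ve^{\lambda y_v(t)}F\big((y_v(r))_{r\le t}\big)=e^{\lambda y}E_yF\big((B_r)_{r\le t}\big),
\end{equation}
where $B$ is a Brownian motion without drift.

\begin{lemma}\label{lem:emb}
\begin{enumerate}[(i)]
\item $P(\sup_tY_t>KY_0)\le1/K$ and $EU_t(x)\le Y_0e^{-\lambda x}$. The mean of the empirical measure at time $t$ has density at most $Y_0t^{-1/2}e^{-\lambda x}$.
\item W.h.p., no blue particle above $2L/3$ creates a red one before time $T\wedge L^3$.
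\end{enumerate}
\end{lemma}

\begin{proof}
The process $Y$ is dominated by the same sum over the BBM, which is a nonnegative martingale. This and \eqref{mto} give (i). Before $T$, the number $n$ of blue particles above $2L/3$ is at most $L^2N^{1/3}$. They create red particles at total rate $Nk_N(n/N)\le CL^4N^{-1/3}$, which gives (ii).
\end{proof}

\subsection{The noise}
Let $P_t\psi(x)=E_0\psi(x+\lambda t-B_t)$ and define
\begin{equation}\label{defv}
v_t=e^{\lambda x}\Big(P_tU_0+\int_0^tP_{t-r}f_N(U_r)\,dr\Big),\qquad J_t=g_t-v_t .
\end{equation}
Since $\lambda^2=2$, we have $v_0=g_0$ and, pathwise,
\begin{equation}\label{eqv}
\partial_tv=\tfrac12\partial_x^2v+J-e^{\lambda x}k_N(U).
\end{equation}
The source is locally bounded. Hence $v$ is a strong solution for $t>0$, and the maximum principle applies to it.

\begin{lemma}\label{lem:noise}
For all $t$ and $x$, $E\,J_t(x)^2\le CY_0\,e^{\lambda(x-L)}$.
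\end{lemma}

\begin{proof}
Let $\phi_r(y)=P_0(y+B_{t-r}-\lambda(t-r)>x)$, where $P_0$ here is the law of $B$ started at $0$. Apply It\^o's formula to $N^{-1}\sum_i\phi_r(y_i(r))=P_{t-r}U_r(x)$ for $0\le r\le t$. Its drift is $P_{t-r}f_N(U_r)(x)$, so $e^{-\lambda x}J_t(x)$ is the terminal value of its martingale part. The predictable quadratic variation of this martingale grows at rate at most
\[
\frac1{N^2}\sum_i\phi_r'(y_i)^2+\frac1{N^2}\sum_i(b_i+d_i)\phi_r(y_i).
\]
The function $\phi_r$ is increasing and $\sum_{i\le n}(b_i+d_i)\le2n$, so the second term is at most $2N^{-1}P_{t-r}U_r(x)$. In the first term, $(\phi_r')^2\le(t-r)^{-1/2}\phi_r'$. Now use Lemma \ref{lem:emb}(i) and the identity $P_te^{-\lambda x}=e^{-t}e^{-\lambda x}$. We get
\[
e^{-2\lambda x}E\,J_t(x)^2\le\frac{Y_0e^{-\lambda x}}N\int_0^te^{-(t-r)}\big(r^{-1/2}(t-r)^{-1/2}+2\big)dr ,
\]
and the integral is bounded uniformly in $t$.
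\end{proof}

\subsection{Two pairs of barriers}
Let
\[
I^-=(\ell_0,L-\ell)\subset I^+=(-\ell,L+\ell),
\]
and let $Q^\pm_t$ be the semigroup of Brownian motion killed outside $I^\pm$. Let $S^\pm$ be its positive eigenfunction: the sine arch on $I^\pm$ with slope one at the left end, extended by zero. It is comparable to the distance to the complement of $I^\pm$, and $S^-\le S^+$.

\begin{lemma}\label{lem:sand}
Let $Y_0\le L$, $0<t\le L^3$ and $x\in\R$. Then
\begin{align}
E[g_t(x);\,t<T]&\le Q^+_tg_0(x)+e^{-\ell},\label{up}\\
E\Big[\big((1-L^{-1})Q^-_tg_0(x)-g_t(x)\big)^+;\,t<T\Big]&\le e^{-\ell/2}.\label{low}
\end{align}
\end{lemma}

\begin{proof}
We have $f_N(u)\le u$, and killing at time $T$ only decreases $U$. Hence the left side of \eqref{up} is a subsolution of the heat equation in the sense of distributions. It vanishes for $x>L+2\log L$. It is at most $e^{\lambda x}$ everywhere, because $U\le1$. After mollifying, the maximum principle on $I^+$ gives \eqref{up} for almost every $x$. Right continuity extends it to all $x$.

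For \eqref{low} we may take $x\in I^-$. On $I^-$ and before $T$ we have $U\le L^2e^{-\lambda\ell_0}$, so $e^{\lambda x}k_N(U)\le L^{-4}g$ by \eqref{k}. Thus
\[
\partial_tv\ge\tfrac12\partial_x^2v-L^{-4}v-2|J|
\]
on $I^-$, and $v\ge-|J|$ at its endpoints. Let $B$ be independent of the system, with exit time $\eta$ from $I^-$. On $\{t<T\}$,
\[
v_t(x)\ge e^{-tL^{-4}}Q_t^-g_0(x)-E_x\Big[|J_{t-\eta}(B_\eta)|\one_{\eta\le t}+2\int_0^{t\wedge\eta}|J_{t-r}(B_r)|\,dr\Big].
\]
By Lemma \ref{lem:noise}, $E|J|\le CL^{1/2}e^{-\lambda\ell/2}$ on the closure of $I^-$. Since $g=v+J$ and $\lambda>1$, \eqref{low} follows.
\end{proof}

\subsection{Regular configurations}
The two bounds are close unless the mass of $g_0$ sits near the barriers. This does happen, for instance when all particles start at one point. We show that it cannot last. Put
\[
Z_t=\langle S^+,g_t\rangle\le LY_t ,
\]
and call a configuration \emph{regular} if
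\[
Y\le L,\qquad Z\ge e^{-\ell/8},\qquad Y\le L^{-1/3}Z .
\]
Any configuration can be translated so that $Y=1$.

\begin{lemma}\label{lem:start}
If $Y_0=1$, there are deterministic $t_1\le100\ell$ and $y\in[\ell_0+2,L-2\ell]$ such that $g_{t_1}(y)\ge e^{-\ell/10}$ w.h.p., uniformly in the initial configuration.
\end{lemma}

\begin{proof}
We have $\lambda\int g_0=1$ and $g_0\le e^{\lambda x}$, and $g_0$ vanishes on $[L,\infty)$. Hence $g_0(y_0)\ge c/L$ for some $y_0\in[-1,L)$.

If $y_0\le3L/4$, take $t_1=1$ and $y=y_0+\ell_0+3$. Since $f_N\ge0$, \eqref{defv} and the Gaussian tail give
\[
v_1(y)\ge e^{\lambda y}P_1U_0(y)\ge g_0(y_0)e^{-\ell_0^2}\ge2e^{-\ell/10}.
\]
By Lemma \ref{lem:noise}, $E|J_1(y)|\le CN^{-1/10}$, and the claim follows.

If $y_0>3L/4$, take $t_1=100\ell$ and $y=y_0-2\ell$. By Biggins' theorem \cite{Bi}, for $0\le a<\lambda$ and along integer times,
\[
r^{-1}\log\#\{v:X_v(r)\ge ar\}\to1-a^2/2\quad\text{a.s.}
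\]
Take $a=\lambda-1/50$. Each particle initially above $y_0$ has, w.h.p., at least $e^{2\lambda\ell-\ell/20}$ descendants above $y$ at time $t_1$ in the BBM. By Markov's inequality, w.h.p.\ at least half of these initial particles do. The probability that any of their descendants reaches $2L/3$ by time $t_1$ is at most $CNe^{t_1}e^{-cL^2/\ell}\to0$. By Lemma \ref{lem:emb}, all the descendants are therefore blue w.h.p. In that case $g_{t_1}(y)\ge\frac12g_0(y_0)e^{-\ell/20}$.
\end{proof}

\begin{proposition}\label{prop:reg}
Let $Y_0=1$ and $\sigma_j=t_1+jL$. W.h.p., uniformly in the initial configuration, the configuration is regular at one of the times $\sigma_1,\dots,\sigma_\ell$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:emb} we may work on the event $\sup_tY_t\le L$. Since $U_{t_1}$ is nonincreasing, Lemma \ref{lem:start} gives $g_{t_1}\ge ce^{-\ell/10}$ on $[y-1,y]$. So $\langle S^-,g_{t_1}\rangle\ge ce^{-\ell/10}$ w.h.p. Apply \eqref{low} from time $t_1$ and integrate against $S^-$. Over a time $\ell L$, the semigroup $Q^-$ multiplies $S^-$ by $1-o(1)$. Markov's inequality and a union bound show that w.h.p.
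\begin{equation}\label{Zrange}
e^{-\ell/8}\le Z_{\sigma_j}\le L^2,\qquad0\le j\le\ell .
\end{equation}

A Brownian motion started at $x$ stays in $I^+$ for a time $L$ with probability at most $CS^+(x)/\sqrt L$. Integrate \eqref{up} over $I^+$, and use $g\le e^{\lambda x}$ to the left of $I^+$. On $\{Y_{\sigma_j}\le L\}$ we obtain
\[
E[Y_{\sigma_{j+1}};\,\sigma_{j+1}<T\mid\mathcal F_{\sigma_j}]\le CL^{-1/2}Z_{\sigma_j}+CLe^{-\ell},
\]
where $(\mathcal F_t)$ is the natural filtration. Since $\ell L^{-1/10}\to0$, it follows that w.h.p.\ $Y_{\sigma_{j+1}}\le L^{-2/5}Z_{\sigma_j}$ for all $j<\ell$.

By \eqref{Zrange}, $Z$ cannot be halved at each of the $\ell$ steps. Choose $j$ with $Z_{\sigma_{j+1}}\ge Z_{\sigma_j}/2$. Then $Y_{\sigma_{j+1}}\le2L^{-2/5}Z_{\sigma_{j+1}}$, so the configuration at time $\sigma_{j+1}$ is regular.
\end{proof}

\subsection{Evolution from a regular configuration}\label{sub:reg}
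From here to the end of Section \ref{sec:tip}, the initial configurations are regular and $t/L^2$ stays in a compact subset of $(0,\infty)$. Constants may depend on this subset. The sequences of configurations and times are otherwise arbitrary, so all limits are uniform in them.

Put $G_t=Q_t^+g_0$ and $A=Z_0/L^3$, so that $e^{-\ell/7}\le A\le1$. With $L_+=L+2\ell$, on $I^+$ we have
\begin{equation}\label{Fourier}
G_t(x)=\sum_{n\ge1}\hat g_n\,e^{-\pi^2n^2t/2L_+^2}\sin\frac{n\pi(x+\ell)}{L_+},\qquad
|\hat g_n|\le n\hat g_1,\quad\hat g_1=\frac{2\pi Z_0}{L_+^2}.
\end{equation}
The bound on $\hat g_n$ comes from $|\sin n\vartheta|\le n\sin\vartheta$ on $[0,\pi]$. Consider the boundary slopes
\[
a_t=\partial_xG_t(-\ell),\qquad a_t'=-\partial_xG_t(L+\ell).
\]
The kernel of $Q_t^+$ is comparable to $S^+(x)S^+(y)/L^3$, so both slopes are comparable to $A$. By \eqref{Fourier}, they change by $o(A)$ over times $o(L^2)$, and $|\partial_x^2G_t|\le CA/L$ on $I^+$. We define the deterministic numbers $m$ and $\rho$ by
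\begin{equation}\label{mrho}
c_we^{\lambda m}=a_t,\qquad\rho=a_t'/a_t .
\end{equation}
Then $|m|\le\ell/8$ and $c\le\rho\le C$.

\begin{lemma}\label{lem:lln}
For all $x\in\R$, $E[\,|g_t(x)-G_t(x)|;\,t<T]\le AL^{3/4}$.
\end{lemma}

\begin{proof}
The Dirichlet heat kernel of $(0,1)$, extended by zero, is Lipschitz in space and time when time ranges over a compact subset of $(0,\infty)$. By scaling, the kernels of $Q_t^+$ and $Q_t^-$ differ by at most $C\ell/L^2$. Put $\underline G=(1-L^{-1})Q_t^-g_0$. Regularity and the bound $G_t\le CAL$ give
\[
0\le G_t-\underline G\le C\ell Y_0L^{-2}+CA\le C\ell AL^{2/3}.
\]
Now write $|g_t-\underline G|=g_t-\underline G+2(\underline G-g_t)^+$, and use Lemma \ref{lem:sand} together with $P(T<\infty)\le1/L$.
\end{proof}

\section{Selection of the wave}\label{sec:bulk}

The left slope determines both the shape and the position of the bulk.

\begin{proposition}\label{prop:bulk}
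If $x_N$ is bounded below and $x_N=o(L)$, then $U_t(m+x_N)/w(x_N)\to1$ in probability. In particular, $m^N_t-\lambda t-m\to0$ in probability.
\end{proposition}

\begin{proof}
Fix $\zeta>0$, and let $w^\pm(x)=w(x-m\mp\zeta)$ and $W^\pm=e^{\lambda x}w^\pm$. By \eqref{wave}, $\frac12\partial_x^2W^\pm=e^{\lambda x}k(w^\pm)$. By \eqref{tail} and \eqref{mrho},
\begin{equation}\label{Wpm}
W^\pm(x)\le CA\big(1+(x-m)^+\big),\qquad W^\pm(x)\sim e^{\pm\lambda\zeta}a_t\,(x-m)\quad\text{as }x-m\to\infty .
\end{equation}
We estimate
\[
\Delta^\pm=\big(\pm(v-W^\pm)-A/L\big)^+
\]
in the rectangle $[t-s,t]\times[-\ell,L/2]$, on the event $\{t<T\}$.

\medskip\noindent\emph{Step 1. A differential inequality.} We claim that, in the sense of distributions,
\begin{equation}\label{kato}
\partial_r\Delta^\pm\le\tfrac12\partial_x^2\Delta^\pm+CL^2\big(|J|+N^{-\gamma/2}\big),
\end{equation}
where $r$ is the time variable. By \eqref{eqv} and Kato's inequality, it suffices to bound $\pm e^{\lambda x}(k(w^\pm)-k_N(U))$ from above where $\Delta^\pm>0$. By \eqref{k} and $g\le L^2$, replacing $k_N$ by $k$ costs at most $CL^2N^{-\gamma/2}$.

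Suppose $\Delta^+>0$. If $U\ge w^+$, then $k(w^+)-k(U)\le0$ because $k$ is nondecreasing. If $U<w^+$, then $J<-A/L$, and
\[
e^{\lambda x}k(w^+)\le W^+\le CAL\le CL^2|J|.
\]
Suppose $\Delta^->0$. If $U\le w^-$, then $k(U)-k(w^-)\le0$. If $U>w^-$, then $J>A/L$, and
\[
e^{\lambda x}k(U)\le v+J\le W^-+J\le CL^2|J|.
\]
This proves \eqref{kato}.

\medskip\noindent\emph{Step 2. The values at time $t-s$.} By Section \ref{sub:reg},
\[
G_{t-s}(y)=a_t\,(y+\ell)\big(1+O(|y|/L)+o(1)\big).
\]
Compare this with \eqref{Wpm}. There are $K,\delta>0$, depending on $\zeta$, such that $W^-\le G_{t-s}\le W^+$ on $[K\ell,\delta L]$. On $[-\ell,K\ell]$ all three functions are $O(A\ell)$. Lemmas \ref{lem:noise} and \ref{lem:lln} then give
\begin{equation}\label{init}
E[\Delta^\pm_{t-s}(y);\,t<T]\le2AL^{3/4},\qquad-\ell\le y\le\delta L .
\end{equation}

\medskip\noindent\emph{Step 3. Conclusion.} Let $x=m+x_N$. By \eqref{kato}, we can bound $\Delta^\pm_t(x)$ by running a Brownian motion from $x$, backwards in time, until it leaves the rectangle. Throughout the rectangle we have $E|J|\le CL^{1/2}N^{-1/4}$ and $\Delta^\pm\le CL^2+|J|$. The expectation on $\{t<T\}$ has four contributions.
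\begin{itemize}
\item The source contributes $O(N^{-c})=o(A)$.
\item Paths that reach $\min\{\delta,1/2\}L$ have probability at most $Ce^{-c\ell^2}$. They contribute $o(A)$.
\item At $-\ell$ we have $\Delta^\pm\le2e^{-\lambda\ell}+|J|$, so paths that exit there contribute $o(A)$.
\item The remaining paths stay above $-\ell$ for a time $s$. They have probability at most $(x+\ell)/\sqrt s\le C\ell^2(1+x_N^+)/L$. By \eqref{init} they contribute $o(A)(1+x_N^+)$.
\end{itemize}
Both $W^\pm(x)$ are comparable to $A(1+x_N^+)$. Hence, w.h.p.,
\[
(1-\zeta)\,w(x_N+\zeta)\le U_t(m+x_N)\le(1+\zeta)\,w(x_N-\zeta).
\]
Since $|w'|\le\lambda w$ and $\zeta$ is arbitrary, the first assertion follows. The second holds because $w$ is strictly decreasing near $0$.
\end{proof}

\section{The extremal process}\label{sec:tip}

We now show that the right slope determines the law of the leading particles. During the last $s$ units of time they evolve as a free BBM, whose Laplace functional solves the F-KPP equation. Computations of this kind appear in \cite{ABK} and, for the domain of attraction of $\cE(\kappa)$, in \cite{CGS2}.

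\subsection{An estimate for the F-KPP equation}
With $u_\varphi$ as in \eqref{uphi}, let $h_r(x)=e^{\lambda x}u_\varphi(r,x)$. By McKean's representation,
\[
\partial_rh=\tfrac12\partial_x^2h-e^{-\lambda x}h^2,\qquad
h_0(x)=e^{\lambda x}\big(1-e^{-\varphi(-x)}\big),\qquad0\le h\le e^{\lambda x}.
\]
Put $M_0(r)=\int h_r\,dx$ and $M_1(r)=\int x^+h_r\,dx$.

To count particles at a diverging distance behind the tip, we need test functions that depend on $N$. Say that $\varphi=\varphi_N$ is of \emph{type B} if it vanishes on $(-\infty,-L^{4/5})$, $h_0\le1$, $M_0(0)\to0$, and $M_1(0)$ has a finite limit. In that case set
\[
C(\varphi)=\sqrt{2/\pi}\,\lim_{N\to\infty}M_1(0).
\]
For BBM itself, such level sets and small initial data are studied in \cite{CHL,MRR}.

\begin{lemma}\label{lem:pde}
Let $\varphi$ be of type A or B. Uniformly in $x\ge-\ell$, with $\eta=x/\sqrt s$,
\[
h_s(x)=\frac1s\Big(C(\varphi)\,\eta^+e^{-\eta^2/2}+o(1)\,e^{-\eta^2/4}\Big)+O(e^{-\ell}).
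\]
\end{lemma}

\begin{proof}
Let $Q^{a}$ be the semigroup of Brownian motion killed on $(-\infty,a]$. In both cases $h\le\sup h_0\le C$. For $\beta>0$, $r\ge0$ and $\delta>0$, the maximum principle gives, on $x\ge-\beta$,
\begin{equation}\label{hsand}
e^{-C\delta e^{-\lambda\beta}}Q^{\beta}_\delta h_r\le h_{r+\delta}\le Q^{-\beta}_\delta h_r+e^{-\lambda\beta}P_x\big(\min_{[0,\delta]}B\le-\beta\big).
\end{equation}
The function $(x-a)^+$ is invariant under $Q^a$, and $Q^a_\delta1\le(x-a)^+/\sqrt\delta$. Integrating \eqref{hsand}, and using $h\le e^{\lambda x}$ for $x<-\beta$, we get
\begin{align}
|M_1(r+\delta)-M_1(r)|&\le\beta M_0(r)+C\delta e^{-\lambda\beta}\big(1+M_1(r)\big),\label{M1}\\
M_0(r+\delta)&\le\delta^{-1/2}\big(M_1(r)+\beta M_0(r)\big)+C(1+\delta)e^{-\lambda\beta}.\label{M0}
\end{align}

We first show that
\begin{equation}\label{atL}
\sqrt{2/\pi}\,M_1(L)\to C(\varphi),\qquad\ell M_0(L)\to0 .
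\end{equation}
The second limit is \eqref{M0} with $r=0$, $\delta=L$, $\beta=\ell$. For type A the first limit is \eqref{Cphi}. For type B, choose $z=z_N\to\infty$ with $M_0(0)\le1/z$. Let $r_0=0$ and $r_n=4^nz^2$ for $n\ge1$. Apply \eqref{M1} and \eqref{M0} on $[r_{n-1},r_n]$ with $\beta=4\log r_n$. For large $N$, induction on $n$ gives
\[
M_0(r_n)\le\frac{2(M_1(0)+3)}{2^nz},\qquad
\sup_{r_{n-1}\le r\le r_n}|M_1(r)-M_1(r_{n-1})|\le C\,\frac{n+\log z}{2^nz}.
\]
Indeed, the second bounds sum to $O(z^{-1}\log z)$, which keeps $M_1\le M_1(0)+1$ and closes the induction. Hence $\sup_r|M_1(r)-M_1(0)|\to0$, and \eqref{atL} holds.

Now use \eqref{hsand} with $r=L$, $\delta=s-L$ and $\beta=\ell$. The function $h_L$ is dominated by the heat flow of $h_0$, and $h_0$ vanishes beyond $L^{4/5}$. So the part of $h_L$ beyond $L^{9/10}$ has mass and first moment $O(e^{-\sqrt L})$. Let $a=\pm\ell$ and $a<y\le L^{9/10}$. Both $a$ and $y$ are $o(\sqrt s)$. By the reflection principle and Taylor's formula, the kernel of $Q^a_\delta$ at $(x,y)$ is
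\[
\frac{y-a}s\Big(\sqrt{2/\pi}\;\eta^+e^{-\eta^2/2}+o(1)\,e^{-\eta^2/4}\Big),
\]
uniformly. Finally, $\int(y-a)^+h_L(y)\,dy=M_1(L)+O(\ell M_0(L))$. By \eqref{atL}, both sides of \eqref{hsand} have the stated form.
\end{proof}

\subsection{The Laplace functional}

\begin{proposition}\label{prop:tip}
For $\varphi$ of type A or B,
\[
E\exp\Big(-\sum_i\varphi\big(y_i(t)-m-L\big)\Big)=\exp\big(-\sqrt\pi\,c_w\,\rho\,C(\varphi)\big)+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Removing the selection.} Start the embedding afresh at time $t-s$, with all particles blue. W.h.p.\ $T=\infty$ and, by Lemma \ref{lem:emb}(ii), every particle that is red at time $t$ has an ancestral path that visits $(-\infty,2L/3]$ during $[t-s,t]$. For both types of test function,
\[
1-e^{-\varphi(x)}\le Ce^{\lambda x}\one_{x\ge-L^{4/5}} .
\]
Sum $1-e^{-\varphi(\cdot-m-L)}$ over the particles of the BBM with such a path. By \eqref{mto}, on $\{t-s<T\}$ this sum has conditional mean at most
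\[
Ce^{-\lambda m}Y_{t-s}\,P\big(\max_{[0,s]}B-\min_{[0,s]}B\ge L/4\big)\le Ce^{\ell}e^{-c\ell^2}\to0 .
\]
We may therefore include the red particles in the Laplace functional. By the branching property it becomes
\begin{equation}\label{prod}
E\prod_i\big(1-e^{-\lambda x_i}h_s(x_i)\big)+o(1),\qquad x_i=m+L-y_i(t-s).
\end{equation}
On $\{t-s<T\}$ all the $x_i$ are at least $-\ell$.

\medskip\noindent\emph{Step 2. A law of large numbers.} Let $\psi$ be Lipschitz with $|\psi|+|\psi'|\le Ce^{-c\eta^2}$. We claim that
\begin{equation}\label{star}
\frac1s\sum_ie^{-\lambda x_i}\psi(x_i/\sqrt s)-\lambda c_w\rho\int_0^\infty\eta\,\psi(\eta)\,d\eta\to0\qquad\text{in probability.}
\end{equation}
Since $e^{\lambda L}=N$, integration by parts shows that the first term equals
\[
\frac{e^{-\lambda m}}{\sqrt s}\int g_{t-s}(m+L-\eta\sqrt s)\Big(\lambda\psi(\eta)-\frac{\psi'(\eta)}{\sqrt s}\Big)d\eta .
\]
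We have $Ae^{-\lambda m}\le C$. By Lemma \ref{lem:lln}, replacing $g_{t-s}$ by $G_{t-s}$ causes an error whose mean absolute value on $\{t-s<T\}$ is $O(L^{3/4}/\sqrt s)=o(1)$. As $\ell\ll\sqrt s\ll L$, for each $\eta$ we have
\[
s^{-1/2}G_{t-s}(m+L-\eta\sqrt s)=a_t'\,\big(\eta^++o(1)\big),
\]
and the left side is at most $CA(1+|\eta|)$. Since $e^{-\lambda m}a_t'=c_w\rho$, dominated convergence gives \eqref{star}.

\medskip\noindent\emph{Step 3. Conclusion.} Insert Lemma \ref{lem:pde} into $\sum_ie^{-\lambda x_i}h_s(x_i)$. The remainder $O(e^{-\ell})$ contributes $O(e^{-\ell}e^{-\lambda m}Y_{t-s})$, which tends to zero. Apply \eqref{star} to $\eta^+e^{-\eta^2/2}$ and to $e^{-\eta^2/4}$. Since $\lambda\int_0^\infty\eta^2e^{-\eta^2/2}d\eta=\sqrt\pi$, we obtain
\[
\sum_ie^{-\lambda x_i}h_s(x_i)-\sqrt\pi\,c_w\,\rho\,C(\varphi)\to0\qquad\text{in probability.}
\]
The largest term of this sum tends to zero in probability. Indeed, each term with $x_i\ge0$ is at most $C/s$. The terms with $x_i\in[-\ell,0)$ have a vanishing sum, by \eqref{star} applied to a narrow bump around $0$. The proposition now follows from \eqref{prod} by bounded convergence.
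\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:tip} and \ref{thm:profile}]
Fix $\tau\ge1$ and condition on the configuration at time $t_N-\tau\log^2N$. Take this time as the origin, and translate space so that $Y_0=1$. Let $\sigma$ be the first of the times in Proposition \ref{prop:reg} at which the configuration is regular. It exists w.h.p., and $\sigma\le2\ell L$.

Conditionally on $\mathcal F_\sigma$, we apply Sections \ref{sub:reg}--\ref{sec:tip} with
\[
t=\tau\log^2N-\sigma=(2\tau+o(1))L^2 .
\]
By \eqref{Fourier}, uniformly over regular configurations,
\begin{equation}\label{sine}
G_t=a_tS^+\big(1+O(e^{-3\pi^2\tau})\big),\qquad\rho=1+O(e^{-3\pi^2\tau}),
\end{equation}
with absolute constants. In what follows we let first $N\to\infty$ and then $\tau\to\infty$. The quantities in the two theorems do not depend on $\tau$.

By Proposition \ref{prop:bulk}, the median in the moving frame differs from $m$ by $o(1)$ in probability. Proposition \ref{prop:tip} for type A, together with \eqref{Lap} and \eqref{sine}, gives convergence of the Laplace functionals and of the law of the maximum. This proves Theorem \ref{thm:tip}.

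For Theorem \ref{thm:profile} we may center at $m$ instead of the median, by using $x_N\pm\zeta$ and the monotonicity of $U_t$. Put $z=L-x_N$. After passing to a subsequence, one of four cases holds.
\begin{enumerate}[(i)]
\item \emph{$x_N$ is bounded below and $x_N=o(L)$.} Then $w_N(x_N)\sim w(x_N)$, and Proposition \ref{prop:bulk} applies.
\item \emph{$x_N\to-\infty$.} The claim follows from (i) and monotonicity.
\item \emph{$x_N\ge cL$ and $z\ge L^{4/5}$.} Then $G_t(m+x_N)\ge cAL^{4/5}$, so $g_t/G_t\to1$ in probability at $m+x_N$, by Lemma \ref{lem:lln}. Use \eqref{sine} and
\[
e^{-\lambda(m+x_N)}a_tS^+(m+x_N)\sim c_we^{-\lambda x_N}\frac L\pi\sin\frac{\pi x_N}L\sim w_N(x_N).
\]
\item \emph{$z\to\infty$ and $z<L^{4/5}$.} For $\vartheta>0$, the function $\varphi=\vartheta z^{-1}e^{-\lambda z}\one_{(-z,\infty)}$ is of type B, with $M_1(0)\to\vartheta/\lambda$ and $C(\varphi)=\vartheta/\sqrt\pi$. Proposition \ref{prop:tip} holds for every $\vartheta$, so
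\[
\frac{NU_t(m+L-z)}{ze^{\lambda z}}-c_w\rho\to0\qquad\text{in probability.}
\]
Use \eqref{sine} and $Nw_N(L-z)\sim c_wze^{\lambda z}$.
\end{enumerate}
Uniform convergence to $w$ follows from pointwise convergence, since the functions are monotone and $w$ is continuous.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diam}]
For the $N$-BBM, $w(x-x_0)=(1+\lambda x)e^{-\lambda x}$ for $x\ge0$, where $x_0$ is fixed by $w(0)=1/2$. Thus $c_w=\lambda e^{-\lambda x_0}$. By \cite{BT}, the stationary empirical measure seen from the leftmost particle converges in probability to the law with tail $(1+\lambda x)e^{-\lambda x}$. Hence the distance from the leftmost particle to the median tends to $x_0$. Apply Theorem \ref{thm:tip} at the point $x-x_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
Fix times $r_1,\dots,r_n\ge0$ and continuous, compactly supported $\varphi_1,\dots,\varphi_n\ge0$. Define $\varphi$ by
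\[
e^{-\varphi(x)}=E\exp\Big(-\sum_j\sum_v\varphi_j\big(x+X_v(r_j)-\lambda r_j\big)\Big).
\]
It is continuous and bounded by $Ce^{-cx^2}$. Since $a_{t+r_j}/a_t\to1$, Proposition \ref{prop:bulk} gives $m^N_{t_N+r_j}-m^N_{t_N}\to\lambda r_j$ in probability. As in Step 1 of Proposition \ref{prop:tip}, selection may be ignored after time $t_N$. The joint Laplace functional is therefore $E\exp(-\langle\varphi,\cE^N_{t_N}\rangle)+o(1)$.

To apply Theorem \ref{thm:tip}, we check that the tails of $\varphi$ are negligible. On the right this follows from tightness of the maximum. Points below $-L^{4/5}$ contribute at most $CNe^{-cL^{8/5}}\to0$. For any $z_N\to\infty$, the function $\varphi\one_{[-L^{4/5},-z_N)}$ is of type B with constant zero, so its contribution vanishes by Proposition \ref{prop:tip}. The limit is thus $E\exp(-\langle\varphi,\cE(\sqrt\pi\,c_w)\rangle)$, which is the joint Laplace functional of the stated BBM.
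\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relax}]
Translate so that $Y_0=1$, and define $\sigma$ as above. If all particles start at one point, $g_0$ is supported on $(-\infty,0]$. By \eqref{mto} and a union bound over the $\ell$ possible values of $\sigma$, the mass of $g_\sigma$ beyond $L^{3/4}$ is w.h.p.\ at most $e^{-L^{1/3}}$. This is negligible compared with $Z_\sigma\ge e^{-\ell/8}$. Since $\sin n\vartheta/\sin\vartheta\to n$ as $\vartheta\to0$, the coefficients in \eqref{Fourier} satisfy $\hat g_n/\hat g_1\to n$. By dominated convergence,
\[
a_t=\frac{\pi\hat g_1}{L_+}\big(\Theta_+(\tau)+o(1)\big),\qquad
a_t'=\frac{\pi\hat g_1}{L_+}\big(\Theta_-(\tau)+o(1)\big),
\]
and likewise for $\tau'$, with the same $\hat g_1$. Both limits now follow from \eqref{mrho} and Propositions \ref{prop:bulk} and \ref{prop:tip}.

If $\xi_0[1]-\xi_0[2]\ge2\log N$, the leader is at $L-o(1)$ after translation, and the other particles contribute at most $1/N$ to $Y_0$. By the same argument, the mass of $g_\sigma$ below $L-L^{3/4}$ is negligible. Then $\hat g_n/\hat g_1\to(-1)^{n+1}n$, which exchanges $\Theta_+$ and $\Theta_-$.
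\end{proof}

\end{document}
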